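\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{lemma}{Lemma}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cI}{\mathcal I}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}

\title{The bimeromorphic Kodaira problem has a negative answer\\ in every dimension at least five}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every $n\ge5$ we construct a simply connected compact K\"ahler $n$-fold, no smooth bimeromorphic model of which has the rational cohomology ring of a projective manifold. Such examples were known in even dimensions $n\ge10$, by work of Voisin. We also construct, for every $n\ge5$, a compact K\"ahler $n$-fold none of whose $\Q$-factorial K\"ahler models with rational singularities has an algebraic approximation. This disproves the modified Kodaira conjecture stated by H\"oring and Peternell. The examples are uniruled.
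\end{abstract}

\section{Introduction}

\subsection*{Known results}

Voisin \cite{V1} constructed, in every dimension $n\ge4$, compact K\"ahler manifolds which do not have the homotopy type of a projective manifold. Simply connected examples exist in every dimension $n\ge4$, by work of Voisin, Oguiso and Wang \cite{V1,Og,Wa}. The bound $4$ is sharp: Kodaira proved that compact K\"ahler surfaces have arbitrarily small projective deformations, and Lin \cite{Lin} proved the same for threefolds.

These examples are blow-ups of manifolds which do deform to projective ones. Buchdahl, Campana and Yau therefore asked whether every compact K\"ahler manifold has a \emph{bimeromorphic model} which deforms to a projective manifold. The best known result is due to Voisin \cite{V2}. In every \emph{even dimension $n\ge10$} she found a compact K\"ahler manifold with no smooth bimeromorphic model having the rational cohomology ring of a projective manifold.\footnote{The introduction of the arXiv version of \cite{V2} says $n\ge8$. The examples have dimension $2k+2$ with $k\ge4$; see also \cite{GS}.} Other dimensions do not follow formally by taking products, since a model of a product need not be a product.

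One may also allow singular models. The \emph{modified Kodaira conjecture} in \cite[\S6.2]{HP} predicts that every compact K\"ahler manifold is bimeromorphic to a $\Q$-factorial compact K\"ahler space with terminal singularities which has an algebraic approximation. Graf and Schwald \cite{GS} showed that one natural terminal model of Voisin's example has no algebraic approximation. They left open whether some other singular model has one.

\subsection*{New results}

\begin{mainthm}\label{A}
For every $n\ge5$ there is a simply connected compact K\"ahler manifold $X$ of dimension $n$ with the following property. If $X'$ is any compact complex manifold bimeromorphic to $X$, then the graded ring $H^*(X',\Q)$ is not isomorphic to the rational cohomology ring of a projective manifold. In particular, $X'$ does not have the homotopy type of a projective manifold.
\end{mainthm}

We call a normal compact complex space $\Q$-factorial if every global Weil divisor on it has a Cartier multiple.

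\begin{mainthm}\label{B}
For every $n\ge5$ there is a compact K\"ahler manifold $\widehat X$ of dimension $n$ with the following property. Let $X'$ be a $\Q$-factorial compact K\"ahler space with rational singularities, bimeromorphic to $\widehat X$. In any proper flat deformation of $X'$, no fibre sufficiently close to $X'$ is projective, or even Moishezon.
\end{mainthm}

Theorem \ref{A} lowers the bound in \cite{V2} from $10$ to $5$ and removes the parity restriction. The statement is false for $n\le3$, so $n=4$ is the only dimension left undecided. Terminal singularities are rational, so Theorem \ref{B} disproves the modified Kodaira conjecture in every dimension $n\ge5$. Our examples are uniruled, so they do not bear on Peternell's conjecture that \emph{minimal} K\"ahler varieties have algebraic approximations.

\subsection*{Method}

Let $T$ be one of the two-dimensional tori with an endomorphism introduced in \cite{V1}. Voisin blows up graphs of endomorphisms in $T\times T$. We instead apply Serre's construction to a union of such graphs. This gives a rank two sheaf $E$ whose class $c=c_2(E)$ is not a Hodge class for any polarizable Hodge structure on $H^1(T\times T,\Q)$. A single $\PP^1$-bundle $\PP(E)$ then carries the whole obstruction. A bimeromorphic modification can change $c$ by the class of a codimension two subtorus, but only if it creates a divisor over that subtorus. In that case the cohomology ring detects the subtorus too, and the obstruction survives.

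Several ideas come from \cite{V1,V2}: the tori $T$, the use of projective bundles over a base without divisors, the Kummer quotient, and the final appeal to the Hodge index theorem. Our use of derivations is an infinitesimal form of Deligne's lemma in \cite[\S3]{V1}.

\subsection*{Conventions}

Fix $n\ge5$ and put $m=n-1$. Cohomology has complex coefficients unless stated otherwise. An endomorphism $\theta$ of a vector space $U$ acts on $\bigwedge U$ as a derivation.

The \emph{grading operator} of a rational Hodge structure is the operator equal to $p-q$ on the $(p,q)$-part. On the cohomology ring of a compact K\"ahler manifold it is a semisimple derivation. In a Hodge structure of given weight, a rational subspace stable under this operator is a Hodge substructure. In particular the operator vanishes on every stable rational line.

\section{Tori and linear algebra}

\subsection{The base torus}

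The polynomial $t^4+t+1$ has no real root. Its Galois group is $\mathfrak S_4$, as one sees by reducing modulo $2$ and $3$. Number its roots so that $\lambda_3=\overline{\lambda_1}$ and $\lambda_4=\overline{\lambda_2}$. The torus
\[
T=\C^2/\{(\psi(\lambda_1),\psi(\lambda_2)):\psi\in\Z[t]\}
\]
has the endomorphism $\phi=\operatorname{diag}(\lambda_1,\lambda_2)$. By \cite[Lemma 1 and Remark 3]{V1}, $NS(T)=0$. So $T$ is simple, is not algebraic, and contains no curve.

Put $A_0=T\times T$. We choose a torus $A$ of dimension $m$ with a surjection $p:A\to A_0$ as follows.
\begin{itemize}
\item If $m=4$, let $A=A_0$.
\item If $m\ge6$, let $A=A_0\times F$, where $F$ is a simple non-algebraic torus of dimension $m-4$.
\item If $m=5$, let $A$ be an extension of $A_0$ by an elliptic curve $F$ such that $A$ has no elliptic quotient.
\end{itemize}
To see that the last choice is possible, write $A_0=\C^4/\Lambda_0$. For $\chi\in\operatorname{Hom}(\Lambda_0,F)\cong F^8$, put $A=(\C^4\times F)/\{(\lambda,\chi(\lambda))\}$. An elliptic quotient of $A$ restricts to an isogeny on $F$. It therefore gives a homomorphism $A\to F$ which is multiplication by some $k\ne0$ on $F$. Then $k\chi$ extends to a holomorphic homomorphism $\C^4\to F$. This excludes only countably many four-dimensional families of $\chi$.

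\begin{lemma}\label{sub}
Every irreducible subvariety of $A$ is a translate of a subtorus. The torus $A$ contains no divisor. It contains no curve if $m\ne5$. If $m=5$, its irreducible curves are the translates of $F$.
\end{lemma}

\begin{proof}
Let $Z\subset A$ be irreducible, and let $A_Z$ be the identity component of its stabilizer. By Ueno's theorem \cite[Theorem 10.9]{Ue}, a translate of $Z/A_Z$ lies in an abelian subvariety of $A/A_Z$. If $Z/A_Z$ is not a point, this abelian variety has dimension at least $2$. That is impossible, because the simple constituents of $A$ are, up to isogeny, $T$, $T$ and (if $m>4$) $F$. The remaining assertions hold because $A$ has no elliptic quotient, and no elliptic subtorus other than $F$ when $m=5$.
\end{proof}

Put $U=H^1(A)$ and $U_0=H^1(A_0)\subset U$. Put $U'=U_0$ if $m=5$, and $U'=U$ otherwise. Thus $\dim U'\ge8$, $\dim U/U'\le2$, and $U'$ restricts to zero on every irreducible curve in $A$.

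Choose eigenvectors of $\phi^*$ on $H^1(T)$ for $\lambda_1,\dots,\lambda_4$ which are defined over the splitting field and are permuted by its Galois group. Let $x_i$ and $x_i'$ be their pull-backs from the first and second factors of $A_0$. Set
\[
V_i=\langle x_i,x_i'\rangle,\qquad W=\langle x_i\wedge x_j: i<j\rangle\subset\textstyle\bigwedge^2U .
\]
Then $U_0=V_1\oplus\dots\oplus V_4$. The subspace $W$ is rational, being the pull-back of $H^2(T)$ from the first factor.

\subsection{The obstruction class}

For $\psi\in\Z[t]$ define $q_\psi:A_0\to T$ by $q_\psi(a,b)=a+\psi(\phi)b$.

\begin{lemma}\label{stab}
There are $\psi_1,\dots,\psi_s\in\Z[t]$, not necessarily distinct, such that the class
\[
c=2\sum_{k=1}^s q_{\psi_k}^*[\mathrm{pt}]\in\textstyle\bigwedge^4U_0\subset\bigwedge^4U
\]
has the following property. Every $\theta\in\End U$ with $\theta c=0$ acts on each of $V_1,\dots,V_4$ as a scalar.
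\end{lemma}

\begin{proof}
Let $\mathcal T=V_1\wedge V_2\wedge V_3\wedge V_4\cong V_1\otimes V_2\otimes V_3\otimes V_4$. Up to a fixed non-zero constant,
\[
q_\psi^*[\mathrm{pt}]=\bigwedge_{i=1}^4\bigl(x_i+\psi(\lambda_i)x_i'\bigr).
\]
The vectors $(\psi(\lambda_i))_i$ are Zariski dense in $\C^4$, so these classes span $\mathcal T$. Their combinations with positive even coefficients are therefore Zariski dense in $\mathcal T$. Consider the following Zariski open conditions on $c\in\mathcal T$.
\begin{enumerate}
\item[(i)] For each partition $\{i,j\}\sqcup\{k,l\}$ of $\{1,2,3,4\}$, the tensor $c\in(V_i\otimes V_j)\otimes(V_k\otimes V_l)$ has rank $4$.
\item[(ii)] The map $\C\oplus\bigoplus_i\mathfrak{sl}(V_i)\to\mathcal T$, $(t,\theta)\mapsto tc+\theta c$, is injective.
\end{enumerate}
Each of the three conditions in (i) is clearly non-empty. For (ii), use $\mathfrak{sl}_2\oplus\mathfrak{sl}_2=\mathfrak{so}_4$, acting on $V_1\otimes V_2$ and on $V_3\otimes V_4$. In orthonormal bases $c$ is a $4\times4$ matrix, and the map becomes $(t,\alpha,\beta)\mapsto tc+\alpha c+c\beta$ with $\alpha,\beta$ skew-symmetric. Take $c=\operatorname{diag}(1,2,3,4)$. An element of the kernel has $t=0$, by the diagonal entries. For $i\ne j$ it satisfies $j\alpha_{ij}+i\beta_{ij}=i\alpha_{ij}+j\beta_{ij}=0$. Hence it is zero. We may thus choose the $\psi_k$ so that (i) and (ii) hold.

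Let $\theta c=0$. Choose a complement $V_5$ of $U_0$ in $U$, and let $\theta_{ji}:V_i\to V_j$ be the blocks of $\theta$. Give $\bigwedge U$ the multigrading defined by $V_1,\dots,V_5$. For $i\le4$ and $j\ne i$, the terms $\theta_{ji}c$ have distinct multidegrees, all different from that of $c$. So each of them vanishes. If $j\le4$, condition (i) gives $\theta_{ji}(u)\wedge u'=0$ for all $u\in V_i$ and $u'\in V_j$, so $\theta_{ji}=0$. If $j=5$, condition (i) gives $\theta_{5i}=0$ directly. Thus $\theta$ preserves $V_1,\dots,V_4$. By (ii) its traceless parts on these spaces vanish.
\end{proof}

We fix the $\psi_k$ and $c$ from now on.

\begin{lemma}\label{pol}
Let $\theta\in\End U$ act on $V_i$ as the scalar $t_i$, for $1\le i\le4$. Suppose that $\theta|_W$ is the grading operator of a polarizable Hodge structure of weight $2$ on $W_\Q$. Then all $t_i$ vanish.
\end{lemma}

\begin{proof}
A polarization is a rational bilinear form $Q$ with $Q(\theta v,v')+Q(v,\theta v')=0$, and with $Q(v,\bar v)\ne0$ for every eigenvector $v\ne0$ of $\theta$. The eigenvector $v=x_1\wedge x_3$ satisfies $\bar v=-v$, so $Q(v,v)\ne0$. Applying the Galois group gives $Q(x_i\wedge x_j,x_i\wedge x_j)\ne0$ for all $i\ne j$. Hence $t_i+t_j=0$ for all $i\ne j$, and all $t_i$ vanish.
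\end{proof}

\subsection{Recovering an endomorphism from degree two}

Put $I=U'\wedge U\subset\bigwedge^2U$. Thus $I=\bigwedge^2U$ unless $m=5$. Since $\dim U/U'\le2$,
\begin{equation}\label{gen}
\textstyle\bigwedge^{2k}U\text{ is spanned by products of $k$ elements of $I$, for every }k\ge2 .
\end{equation}

\begin{lemma}\label{plucker}
Let $a:I\to\bigwedge^2U$ be linear. Suppose that $\sum_r\bigl(a(v_r)v_r'+v_ra(v_r')\bigr)=0$ whenever $v_r,v_r'\in I$ and $\sum_rv_rv_r'=0$. Then $a$ is induced by some $\theta\in\End U$.
\end{lemma}

\begin{proof}
Choose a basis $(e_i)$ of $U$ whose first $d\ge8$ vectors form a basis of $U'$. The maps satisfying the hypothesis form a representation of the diagonal torus, whose basic characters we denote by $\varepsilon_i$. So we may assume that $a$ is a non-zero weight vector. The relation $(e_ie_j)^2=0$ shows that every monomial of $a(e_ie_j)$ contains $e_i$ or $e_j$. Hence the weight of $a$ is $0$, or $\varepsilon_l-\varepsilon_k$ with $k\ne l$. We use the relations
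\begin{equation}\label{rel}
(e_ie_j)(e_ke_{j'})+(e_ie_{j'})(e_ke_j)=0 .
\end{equation}

Suppose the weight is $\varepsilon_l-\varepsilon_k$. Then $a(e_ke_j)=a_je_le_j$ for $e_ke_j\in I$ with $j\ne k,l$, and $a$ kills the other basis monomials. Given two such indices $j,j'$, choose $i\le d$ outside $\{k,l,j,j'\}$. Then \eqref{rel} gives $a_j=a_{j'}$. So $a$ is induced by a multiple of the elementary endomorphism $e_k\mapsto e_l$.

Suppose the weight is $0$, so that $a(e_ie_j)=a_{ij}e_ie_j$ with $a_{ij}=a_{ji}$. By \eqref{rel}, the difference $b_{jj'}=a_{ij}-a_{ij'}$ is independent of $i\le d$, $i\ne j,j'$. It follows that $b_{jj'}+b_{j'j''}=b_{jj''}$, so $b_{jj'}=t_j-t_{j'}$ for some scalars $t_j$. For $i\le d$, the number $a_{ij}-t_i-t_j$ is then independent of $j$. By symmetry it is also independent of $i$. Adding a common constant to the $t_j$, we get $a_{ij}=t_i+t_j$.
\end{proof}

\section{The examples}

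Write $\iota$ for multiplication by $-1$ on any torus. Choose $a_1,\dots,a_s\in T$ so that the $2s$ points $\pm a_k$ are distinct. Put
\[
G_k=q_{\psi_k}^{-1}\{a_k,-a_k\},\qquad G=\bigcup_kG_k\subset A_0 .
\]
Each non-zero element of $\Z[\phi]$ is an isogeny. So the set $\Sigma=\bigcup_{k\ne l}G_k\cap G_l$ is finite. The surface $G$ is $\iota$-invariant, contains no $2$-torsion point, and has class $c$.

\subsection{The sheaf}

We use Serre's construction (see \cite[Ch.~5, \S4]{GH}). Let $\cI_k\subset\cO_T$ be the ideal of $\{\pm a_k\}$. There is an $\iota$-equivariant exact sequence
\[
\Ext^1(\cI_k,\cO_T)\longrightarrow H^0(\mathcal Ext^1(\cI_k,\cO_T))=\C\oplus\C\longrightarrow H^2(T,\cO_T)=\C .
\]
The second map is Serre dual to evaluation of a holomorphic $2$-form at the two points, so it is surjective. The involution exchanges the two middle summands and acts trivially on $H^2(T,\cO_T)$. The kernel of the second map is thus the anti-invariant line, whose generator has both coordinates non-zero. Lift this generator to an anti-invariant class $\xi_k\in\Ext^1(\cI_k,\cO_T)$. Since $\xi_k$ generates $\mathcal Ext^1$ at both points, the middle term $E_k$ of the corresponding extension is locally free.

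The map $q_{\psi_k}$ is flat, so $q_{\psi_k}^*\xi_k\in\Ext^1(\cI_{G_k},\cO_{A_0})$. Restrict these classes to $\cI_G\subset\cI_{G_k}$ and add them. We obtain an extension
\[
0\longrightarrow\cO_{A_0}\longrightarrow E\longrightarrow\cI_G\longrightarrow0 .
\]
Its class is anti-invariant. Hence it is an $\iota$-equivariant extension, once the action on the subsheaf $\cO_{A_0}$ is twisted by the sign character.

Near a point of $G_k\setminus\Sigma$ the extensions with index $l\ne k$ split, so $E$ is locally isomorphic to $q_{\psi_k}^*E_k$ there. Thus on $A_0\setminus\Sigma$ the sheaf $E$ is a rank two vector bundle with trivial determinant, and it has a section with zero scheme $G\setminus\Sigma$. On this open set $c_1(E)=0$ and $c_2(E)=c$.

\subsection{The manifolds}

Take the component of $\PP(E)=\operatorname{Proj}\operatorname{Sym}E$ which dominates $A_0$. Let $P_0$ be an $\iota$-equivariant projective resolution of it which is an isomorphism over $A_0\setminus\Sigma$. Define
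\[
\widehat X=P_0\times_{A_0}A .
\]
This is an $n$-dimensional compact manifold with an involution $\iota$. It is projective over $A$, hence K\"ahler.

Let $\widehat X_1$ be the blow-up of $\widehat X$ along the fixed locus of $\iota$, and define
\[
X=\widehat X_1/\iota .
\]
This is a manifold. A quotient of a compact K\"ahler manifold by a finite group is a K\"ahler space \cite{Va}. So $X$ and $A/\iota$ are K\"ahler.

\begin{lemma}\label{pi1}
The manifold $X$ is simply connected.
\end{lemma}

\begin{proof}
Write $A=\C^m/\Lambda$. The map $\widehat X_1\to A$ is a $\PP^1$-bundle outside a subset of codimension at least $2$ in $A$. The fundamental group of this bundle is $\Lambda$ and surjects onto $\pi_1(\widehat X_1)$. Hence $\pi_1(\widehat X_1)\to\pi_1(A)$ is an isomorphism.

So $X$ is the quotient of the simply connected manifold $\widehat X_1\times_A\C^m$ by $\Lambda\rtimes\{\pm1\}$. This group is generated by the elements covering the maps $z\mapsto\lambda-z$, $\lambda\in\Lambda$. Each such element has a fixed point. Indeed, the fibre of $\widehat X$ over the $2$-torsion point $\lambda/2$ is a $\PP^1$. The involution has a fixed point on it, and fixes the points of $\widehat X_1$ above that point. By Armstrong's theorem \cite{Ar}, the quotient of a simply connected manifold by a properly discontinuous group generated by elements with fixed points is simply connected.
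\end{proof}

\section{The cohomology of an arbitrary model}\label{models}

We treat two cases together.
\begin{enumerate}
\item[(A)] $Y=A/\iota$, and $X'$ is a compact complex manifold bimeromorphic to $X$.
\item[(B)] $Y=A$, and $X'$ is a $\Q$-factorial compact K\"ahler space with rational singularities bimeromorphic to $\widehat X$.
\end{enumerate}

\subsection{The base}

Put $B=H^*(Y)$. This is $\bigwedge^{\rm even}U$ in case (A) and $\bigwedge U$ in case (B). Fix a K\"ahler class $y\in B^2$. The space $Y$ is a rational homology manifold, so it satisfies Poincar\'e duality. If $S\subset Y$ is analytic of codimension at least $2$, then $H^2(Y)\cong H^2(Y\setminus S)$. Moreover the kernel of $H^4(Y)\to H^4(Y\setminus S)$ is spanned by the classes of the codimension two components of $S$.

By Lemma \ref{sub}, $Y$ has no divisors, and every irreducible $Z\subset Y$ is the image of a translate of a subtorus. Let $L_Z\subset U$ be the kernel of restriction to this subtorus. The class $[Z]$ generates the top exterior power of $L_Z$. For $w\in B$ we therefore have
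\begin{equation}\label{restr}
w|_Z=0\iff w\in L_Z\wedge\textstyle\bigwedge U\iff w\cdot[Z]=0 .
\end{equation}

Define $\Gamma\subset Y$ as follows. In case (B) it is empty. In case (A) it is the singular set of $Y$ if $m\ne5$, and the image of $p^{-1}(A_0[2])$ if $m=5$. By Lemma \ref{sub}, $\Gamma$ contains all rational curves of $Y$. It also contains all singular points. It has dimension at most $1$ and codimension at least $4$.

Let $S_0$ be the union of $\Gamma$ and the image of $p^{-1}(\Sigma)$. It has codimension at least $4$. Over $Y\setminus S_0$ our example ($X$ or $\widehat X$) is a $\PP^1$-bundle $P$. The section of $E$ defines a section of $\cO_{\PP(E)}(1)$ whose zero divisor is $\iota$-invariant. This gives a prime divisor $H\subset P$ of degree one on the fibres. Since $c_1(E)=0$ and $c_2(E)=c$, we have $[H]^2=-c$ in $H^4(P)$. (In case (A), check this on the \'etale double cover.) Hence
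\begin{equation}\label{segre}
[H],\ [H]^2,\ [H]^3\quad\text{push forward to}\quad 1,\ 0,\ -c\quad\text{on }Y\setminus S_0 .
\end{equation}

\subsection{A common resolution}

By Hironaka's theorems, some smooth projective modification $X''$ of our example maps holomorphically to $X'$. It is K\"ahler. Write
\[
\pi:X''\to X',\qquad g:X''\to Y
\]
for the two maps. In case (A) we arrange that $\pi$ is a composite of blow-ups with smooth centres. To do so, replace $X''$ by such a composite which dominates it. The new manifold is projective over $X'$, hence over the old $X''$, so it is still K\"ahler.

\emph{Each fibre of $\pi$ is mapped by $g$ to a point or into $\Gamma$.} In case (A), this holds because the fibres of $\pi$ are connected by chains of rational curves. In case (B), the exponential sequence and $R^1\pi_*\cO=0$ give $R^1\pi_*\Z=0$. So the map from a fibre to $A$ lifts to $\C^m$ and is constant.

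Consequently $g$ descends to a proper holomorphic map
\[
f:X'\setminus\pi(g^{-1}\Gamma)\longrightarrow Y\setminus\Gamma .
\]
A modification of a normal $n$-dimensional space is an isomorphism outside a subset of the target of dimension at most $n-2<\dim Y$. So there is a proper analytic subset $S\subset Y$, containing $S_0$, such that $X''$, $X'$ and $P$ are isomorphic over $Y\setminus S$. Since $Y$ has no divisors, $S$ has codimension at least $2$.

Call a prime divisor $D\subset X''$ \emph{vertical} if $g(D)\ne Y$. The vertical divisors are exactly the divisorial components of $g^{-1}(S)$. Let $N\subset H^2(X'')$ be the span of their classes.

Call a prime divisor $D'\subset X'$ vertical if its strict transform $D$ is vertical, and then put $Z(D')=g(D)$. The pull-back $\pi^*D'$ is an effective $\Q$-divisor lying over $Z(D')\cup\Gamma$. A subvariety of $Y$ is \emph{visible} if it has codimension two and equals $Z(D')$ for some vertical $D'\subset X'$. Let
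\[
R\subset B^4
\]
be the span of the classes of the visible subvarieties. Finally, let $H'\subset X'$ be the strict transform of $H$, and put $h=\pi^*[H']$.

\subsection{The class $c$ survives modulo visible classes}

\begin{lemma}\label{extend}
Let $\Omega=Y\setminus\bigl(S_0\cup\bigcup_{D'}Z(D')\bigr)$, where $D'$ runs over the vertical divisors of $X'$. Then the bimeromorphic map $\Phi:f^{-1}(\Omega)\dashrightarrow P|_\Omega$ is holomorphic, and $\Phi^*H=H'$ on $f^{-1}(\Omega)$.
\end{lemma}

\begin{proof}
The map $\Phi$ is an open embedding on $X^\circ=f^{-1}(\Omega\setminus S)$. By the definition of $\Omega$, the complement of $X^\circ$ in the normal space $f^{-1}(\Omega)$ has codimension at least $2$. So the second assertion follows from the first.

The first assertion is local on $\Omega$. We may assume that $P=\Omega\times\PP^1$ and that $\cO(H)$ is the pull-back of $\cO_{\PP^1}(1)$. Regard the affine coordinate $u$ of $\PP^1$ as a meromorphic function on $f^{-1}(\Omega)$, with zero divisor $H_0$ and polar divisor $H_\infty$. By normality it suffices to show that $H_0\cap H_\infty=\emptyset$.

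Suppose that $x\in H_0\cap H_\infty$. The divisor $H_0$ is linearly equivalent to $H'$, so $kH_0$ is Cartier for some $k>0$. Let $a$ be a local equation of $kH_0$ at $x$. On $X^\circ$ the divisors $H_0$ and $H_\infty$ are disjoint, and the holomorphic vector field $\zeta=u\,\partial/\partial u$ vanishes along both. Near a point of $H_0\cap X^\circ$ the function $a$ is $u^k$ times a unit, and away from $H_0$ it is a unit. Thus $\zeta(a)/a$ is holomorphic on $X^\circ$ near $x$. It equals $k$ on $H_0\cap X^\circ$ and $0$ on $H_\infty\cap X^\circ$. By normality it extends holomorphically to $x$, where it takes both values. This is a contradiction.
\end{proof}

\begin{lemma}\label{basic}
\begin{enumerate}
\item[(a)] We have $g_*h=1$ and $g_*(h^2)=0$. For $\nu\in N$ and $\beta\in H^2(X'')$ we have $g_*\nu=0$ and $g_*(\nu\beta)=0$.
\item[(b)] The map $g^*$ is injective. Regarding $B$ as a subring of $H^*(X'')$, we have
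\[
H^2(X'')=B^2\oplus\C h\oplus N .
\]
If $\beta=v+bh+\nu$ in this decomposition, then $b=g_*\beta$ and $v=g_*(h\beta)$.
\item[(c)] We have $g_*(h^3)\equiv-c\pmod R$.
\item[(d)] If $D'\subset X'$ is vertical and $z\in H^4(X'')$, then $g_*(z\cdot\pi^*[D'])$ is a multiple of $[Z(D')]$ when $Z(D')$ is visible, and is zero otherwise.
\end{enumerate}
\end{lemma}

\begin{proof}
The identities in (a) lie in $B^0$ and $B^2$, so they can be checked over $Y\setminus S$. There $\nu$ vanishes and \eqref{segre} applies.

For (b), injectivity follows from $g_*(h\cdot g^*w)=w$. By the Leray--Hirsch theorem, $H^2(g^{-1}(Y\setminus S))=B^2\oplus\C h$. The kernel of restriction from $H^2(X'')$ to this group is $N$. This gives the decomposition, and the formulas follow from (a).

For (c), Lemma \ref{extend} shows that over $\Omega$ the class $h$ is the pull-back of $[H]$ by the proper modification $\Phi\circ\pi$. By \eqref{segre}, $g_*(h^3)+c$ vanishes on $\Omega$. The codimension two components of $Y\setminus\Omega$ are the visible subvarieties, so (c) follows.

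The class in (d) comes from $H_{2m-4}(Z(D')\cup\Gamma)$, which proves (d).
\end{proof}

\subsection{Vertical divisors are detected by products}

\begin{lemma}\label{neg}
\begin{enumerate}
\item[(a)] Let $Z=Z(D')$ be visible, and put $\alpha=\pi^*[D']$. Let $\gamma$ be a K\"ahler class on $X''$ or, in case (B), the pull-back of a K\"ahler class on $X'$. Then $g_*(\alpha^2\gamma)$ is a non-zero multiple of $[Z]$.
\item[(b)] Let $w\in B$ and $\nu=\sum_Dn_D[D]$, where $D$ runs over the vertical divisors of $X''$ and $n_D\in\C$. If $w\nu=0$, then $w|_{g(D)}=0$ for every $D$ with $n_D\ne0$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $0\le e\le m-2$ consider the symmetric form
\[
\langle\alpha,\beta\rangle_e=\int_{X''}\alpha\,\beta\,y^e\gamma^{m-1-e}\qquad\text{on }H^{1,1}(X'',\R).
\]
By the mixed Hodge index theorem \cite{DN}, the form defined in this way by a product of $n-2$ K\"ahler classes has exactly one positive eigenvalue. The classes $y$ and $\gamma$ are limits of K\"ahler classes on $X''$, so our form has at most one. Suppose $\langle y,y\rangle_e>0$. Then the form is negative semidefinite on $y^\perp$, and any isotropic vector of $y^\perp$ lies in the kernel of the whole form. Therefore
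\begin{equation}\label{index}
\langle y,y\rangle_e>0,\quad\langle\alpha,y\rangle_e=0,\quad\langle\alpha,\gamma\rangle_e>0\quad\Longrightarrow\quad\langle\alpha,\alpha\rangle_e<0 .
\end{equation}

(a) Take $e=m-2$. The first hypothesis of \eqref{index} holds because $\gamma$ has positive degree on a general fibre of $g$. The second holds because $y^{m-1}$ vanishes on $Z\cup\Gamma$. For the third, every component of $\pi^*D'$ contributes a non-negative integral, and the strict transform of $D'$ contributes a positive one. So $\int_Yg_*(\alpha^2\gamma)\,y^{m-2}<0$. Now apply Lemma \ref{basic}(d).

(b) Take $\gamma$ K\"ahler. By \eqref{index}, $\langle\alpha,\alpha\rangle_e<0$ for every non-zero effective real combination $\alpha$ of vertical divisors whose images have dimension $e$. Also $\langle D_1,D_2\rangle_e\ge0$ for distinct prime divisors. Splitting a real combination into its positive and negative parts, we see that the Gram matrix of the vertical divisors with $e$-dimensional image is negative definite.

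If $w|_{g(D)}=0$, then $w[D]=0$. So we may delete all such terms from $\nu$, and we must show that nothing remains. Otherwise, among the images of the remaining divisors choose one, $Z$, of maximal dimension $e$. Let $\nu_Z$ be the part of $\nu$ formed by the divisors with image $Z$. By definiteness there is a divisor $D_0$ with image $Z$ and $\langle\nu_Z,D_0\rangle_e\ne0$. Every remaining divisor $D$ with $g(D)\ne Z$ satisfies $\dim(g(D)\cap Z)<e$. Hence
\[
g_*\bigl(\nu\,[D_0]\,\gamma^{m-1-e}\bigr)=t\,[Z],\qquad t=\langle\nu_Z,D_0\rangle_e\Big/\int_Zy^e\ne0 .
\]
Thus $w[Z]=0$. By \eqref{restr} we get $w|_Z=0$, a contradiction.
\end{proof}

\section{Proof of Theorem \ref{A}}

We are in case (A). By Lemma \ref{pi1}, $X$ is simply connected. Suppose that $H^*(X',\Q)\cong H^*(M,\Q)$ as graded rings, with $M$ projective. Transport the Hodge structure of $M$ to $H^*(X')$, and let $\delta$ be its grading operator. From now on, Hodge types refer to this structure.

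We regard $H^*(X')$ and $B$ as subrings of $H^*(X'')$. We claim that
\[
I\subset H^2(X'),\qquad\text{and hence, by \eqref{gen},}\qquad B^k\subset H^k(X')\ \text{ for }k\ge4 .
\]
Indeed, a class in $I$ has degree zero on every curve of $Y$, hence on every curve of $X''$. On a blow-up with smooth centre, a degree two class with this property is a pull-back. The class downstairs has the same property, since every curve there is the image of a curve. The claim follows by induction on the number of blow-ups in $\pi$.

Let $Z\subset Y$ be irreducible. If $\dim Z\le1$, then $I|_Z=0$. If $\dim Z\ge2$, then $y^2|_Z\ne0$, so $I|_Z\ne0$ by \eqref{gen}. Let $N_1\subset N$ be the span of the vertical divisors $D$ with $\dim g(D)\le1$. Then
\begin{equation}\label{kill}
I\cdot N_1=0 .
\end{equation}

\medskip\noindent\textbf{Step 1.} \emph{There is $\theta\in\End U$ such that $\delta v-\theta v\in N_1$ for all $v\in I$, and $\delta=\theta$ on $B^k$ for all $k\ge4$.}

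For $v\in I$ write
\[
\delta v=a(v)+b(v)h+\nu(v),\qquad\nu(v)=\sum_Dn_D(v)[D],
\]
with $a(v)\in B^2$, and with $a$, $b$, $n_D$ linear in $v$. Take $v=u'\wedge u$ with $u'\in U'$ and $u\in U$. Then $v^2=0$, so $v\cdot\delta v=0$. Applying $g_*$ gives $b(v)v=0$. Such $v$ span $I$, so $b=0$. Multiplying by $h$ and applying $g_*$ gives $v\,a(v)=0$. Hence $v\,\nu(v)=0$.

By Lemma \ref{neg}(b), the product $n_D(u'\wedge u)\cdot(u'\wedge u)|_{g(D)}$ vanishes identically on $U'\times U$. If $\dim g(D)\ge2$, the second factor is a non-zero polynomial map, so $n_D=0$. Thus $\delta v-a(v)\in N_1$ for all $v\in I$.

By \eqref{kill}, $\delta(vv')=a(v)v'+v\,a(v')$ for $v,v'\in I$. So Lemma \ref{plucker} applies and gives $\theta$. The equality $\delta=\theta$ on $B^k$ for $k\ge4$ follows from \eqref{gen} and \eqref{kill}.

\medskip\noindent\textbf{Step 2.} \emph{For $z\in H^k(X')$ with $k\in\{2,4,6\}$, we have $g_*(\delta z)=\theta(g_*z)$.}

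The operator $\delta$ vanishes on the stable rational lines $H^{2n}(X')$ and $B^{2m}$. So $\theta$ vanishes on $B^{2m}$. Let $w\in B^{2n-k}$. Since $2n-k\ge4$, Step 1 gives $\delta w=\theta w$. Therefore
\[
\int_Yg_*(\delta z)\,w=\int_{X'}\delta z\cdot w=-\int_{X'}z\cdot\theta w=-\int_Yg_*z\cdot\theta w=\int_Y\theta(g_*z)\,w .
\]
We conclude by Poincar\'e duality on $Y$.

\medskip\noindent\textbf{Step 3.} \emph{We have $\theta R=0$.}

Let $Z=Z(D')$ be visible, and put $\alpha=\pi^*[D']\in H^2(X')$. Let $w\in L_Z\wedge\bigwedge^3U\subset B^4$. Then $w$ vanishes on $Z$ and on $\Gamma$, so $\alpha w=0$. It follows that
\[
\alpha^2\cdot\theta w=\alpha\,\delta(\alpha w)-(\alpha w)\,\delta\alpha=0 .
\]
Multiply by a K\"ahler class of $X''$ and apply $g_*$. Lemma \ref{neg}(a) gives $[Z]\cdot\theta w=0$. Since $[Z]\cdot w=0$, we deduce $\theta[Z]\cdot w=0$.

Thus for each $u\in L_Z$, the $5$-form $\theta[Z]\wedge u$ is annihilated by $\bigwedge^3U$. As $\dim U\ge8$, this $5$-form is zero. Therefore $\theta[Z]\in\bigwedge^4L_Z=\C[Z]$. The rational line $\C[Z]$ is then $\delta$-stable, so $\theta[Z]=\delta[Z]=0$.

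\medskip\noindent\textbf{Step 4.} \emph{We have $\theta c=0$.}

By Step 2 and Lemma \ref{basic}(a),
\[
g_*(\delta h)=\theta(1)=0,\qquad 2g_*(h\,\delta h)=\theta\bigl(g_*(h^2)\bigr)=0 .
\]
Lemma \ref{basic}(b) shows that $\delta h\in N$. Since $\delta h\in H^2(X')$, we have $\delta h=\pi^*\pi_*\delta h$. So $\delta h$ is a linear combination of classes $\pi^*[D']$ with $D'$ vertical. Step 2 and Lemma \ref{basic}(d) now give
\[
\theta\bigl(g_*(h^3)\bigr)=3g_*(h^2\,\delta h)\in R .
\]
By Lemma \ref{basic}(c) and Step 3, $\theta c\in R$, and so $\theta^2c=0$. On $B^4$ the operator $\theta=\delta$ is semisimple. Hence $\theta c=0$.

\medskip\noindent\textbf{Step 5.} \emph{The contradiction.}

Put $J=N_1\cap H^2(X')$. We claim that
\[
J=\{\beta\in H^2(X'):\beta\cdot B^4=0\}.
\]
One inclusion follows from \eqref{gen} and \eqref{kill}. Conversely, let $\beta=v+bh+\nu$ annihilate $B^4$. For all $w\in B^4$ we have $bw=g_*(\beta w)=0$ and $vw=g_*(h\beta w)=0$. So $b=0$ and $v=0$. Then $\nu y^2=0$, and Lemma \ref{neg}(b) gives $\nu\in N_1$. This proves the claim. Since $B^4$ is rational and $\delta$-stable, so is $J$.

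By Step 4 and Lemma \ref{stab}, $\theta$ acts as a scalar on each $V_i$. In particular it preserves $W\subset I$. By Step 1, $\delta v-\theta v\in J$ for $v\in W$. Thus $W\oplus J$ is a Hodge substructure of $H^2(M)$. The quotient $(W\oplus J)/J\cong W$ is polarizable, because $M$ is projective, and its grading operator is $\theta|_W$. Lemma \ref{pol} gives $\theta|_W=0$, that is, $\delta W\subset J$.

Let $v\in W$ be real. Then $v^{2,0}=\frac18(\delta^2+2\delta)v$ lies in $J$, so $v\cdot v^{2,0}=0$ by \eqref{kill}. The $(2,2)$-component of this equation is $\overline{v^{2,0}}\cdot v^{2,0}=0$. By the Hodge--Riemann relations on $M$, $v^{2,0}=0$. Therefore $W_\R\subset H^{1,1}(M,\R)$.

Finally, choose $0\ne u\in H^1(T,\R)$. The subspace $u\wedge H^1(T,\R)\subset W_\R$ has dimension $3$, and the product of any two of its elements is zero. This contradicts the Hodge index theorem on $M$, by which an isotropic subspace of $H^{1,1}(M,\R)$ has dimension at most $1$. \qed

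\section{Proof of Theorem \ref{B}}

We are in case (B) of Section \ref{models}, so $f:X'\to A$ is holomorphic. We regard $B=\bigwedge U$ as a subring of $H^*(X')$ through $f^*$, and we now write $h$ for $[H']\in H^2(X',\Q)$. Put $f_*=g_*\pi^*$. Then $\int_Af_*z\cdot w=\int_{X'}z\,w$ for $z\in H^*(X')$ and $w\in B$.

Holomorphic forms on a $\PP^1$-bundle come from the base, and forms on $A\setminus S$ extend to $A$. Since $X'$ has rational singularities, we get
\[
h^i(X',\cO)=h^i(X'',\cO)=h^0(X'',\Omega^i)=\binom mi .
\]

Consider a proper flat deformation of $X'$, with fibres $X_t$. We use the following standard facts, valid for all $t$ close to the base point.
\begin{itemize}
\item The fibre $X_t$ is normal and connected of dimension $n$, and $h^i(X_t,\cO)\le\binom mi$. This is openness of normality together with Grauert's semicontinuity theorem.
\item Classes on $X'$ extend to a neighbourhood in the total space. Restricting them gives a ring homomorphism $H^*(X',\Q)\to H^*(X_t,\Q)$. It preserves integrals of top degree classes, since by flatness the fundamental cycles of $X_t$ and $X'$ are homologous in that neighbourhood.
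\end{itemize}

Suppose that such a fibre $X_t$ is Moishezon. Choose a resolution $M\to X_t$ with $M$ projective. Let $\delta$ be the grading operator on $H^*(M)$, and let $\rho:H^*(X')\to H^*(M)$ be the composite homomorphism. The image $K$ of $H^*(X_t)$ in $H^*(M)$ is a Hodge substructure, by functoriality of mixed Hodge structures (\cite{De}; see \cite{Fu} for Moishezon spaces). Its component $K^{0,i}$ is the image of $H^i(X_t,\C)\to H^i(M,\cO)$. This map factors through $H^i(X_t,\cO)$, so
\begin{equation}\label{bound}
\dim K^{0,i}\le\binom mi .
\end{equation}

For $w\in B^{2m}$ we have $\int_M\rho(hw)=\int_Aw$. By Poincar\'e duality on $A$, the map $\rho$ is injective on $B$. We identify $B$ with $\rho(B)\subset K$. By \eqref{bound}, $\dim K^1\le2m$, so $K^1=U$. Thus $B=\bigwedge U$ is a Hodge substructure of $H^*(M)$. On it, $\delta$ is induced by an endomorphism $\theta$ of $U$ with eigenvalues $\pm1$. Since $\dim B^{0,2}=\binom m2$, the bound \eqref{bound} also gives $K^{2,0}\oplus K^{0,2}\subset B^2$. Hence
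\begin{equation}\label{inB}
\delta\rho(\beta)\in B^2\qquad\text{for all }\beta\in H^2(X').
\end{equation}

Define $\kappa:H^{k+2}(M)\to B^k$ by $\int_A\kappa(z)\,w=\int_Mz\,w$ for all $w\in B^{2m-k}$. This map is $B$-linear and satisfies $\kappa\rho=f_*$. The computation of Step 2 above gives $\kappa\delta=\theta\kappa$.

Put $N'=\{\beta\in H^2(X'):f_*(h\beta)=0\}$. By Lemma \ref{basic}(a), $N'$ contains $h$ and the classes of all vertical divisors of $X'$. Using \eqref{inB} and $\kappa(\rho(h))=1$, we find
\[
0=\theta f_*(h^2)=2\kappa\bigl(\rho(h)\,\delta\rho(h)\bigr)=2\,\delta\rho(h).
\]
Then for every $\beta\in N'$,
\[
0=\theta f_*(h\beta)=\kappa\bigl(\rho(h)\,\delta\rho(\beta)\bigr)=\delta\rho(\beta).
\]
It follows that
\begin{equation}\label{triple}
\theta f_*(\beta_1\beta_2\beta_3)=0\qquad\text{for all }\beta_1,\beta_2,\beta_3\in N'.
\end{equation}

Let $\omega$ be a K\"ahler class on $X'$. The class $\omega'=\omega-f_*(h\omega)$ lies in $N'$. Let $Z=Z(D')$ be visible. Since $f_*([D']^2)=0$, we have $f_*([D']^2\omega')=f_*([D']^2\omega)$. By Lemma \ref{neg}(a) this is a non-zero multiple of $[Z]$. So \eqref{triple} gives $\theta R=0$. It also gives $\theta f_*(h^3)=0$. By Lemma \ref{basic}(c), $\theta c=0$.

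By Lemma \ref{stab}, $\theta$ acts on each $V_i$ as a scalar $t_i$, and necessarily $t_i=\pm1$. Then $W$ is a Hodge substructure of $H^2(M)$, so it is polarizable. Lemma \ref{pol} gives $t_i=0$, a contradiction. \qed

\end{document}
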